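# Limiting states of the Schelling model in higher dimensions and with many opinions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Schelling model with window size $w$, each node of an $N$-dimensional lattice repeatedly adopts the most frequent of $M$ opinions within distance $w$. Holden and Sheffield found the scaling limit, as $w\to\infty$, of the early dynamics on the torus and on $\mathbb Z$, and of the final configuration when $N=1$ and $M=2$. We extend both results. For two opinions on a torus of any dimension, the final configuration has a scaling limit, which is almost surely either a consensus or a family of flat parallel stripes. On $\mathbb Z$ the final configuration has a scaling limit for every $M$. The early dynamics have a scaling limit on $\mathbb Z^N$ for all $N$ and $M$. The first result solves the two-opinion case of a problem of Holden and Sheffield, and the other two confirm conjectures of theirs.

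## 1 Introduction

Schelling [Sch71] proposed his model to show how local preferences can produce large segregated regions. This paper determines the shape of those regions when the initial state is random and the range of interaction is large. Section 1.1 reviews earlier work and Section 1.2 outlines the proofs. Sections 1.3 and 1.4 contain the definitions and results.

### 1.1 History

Brandt, Immorlica, Kamath and Kleinberg [BIKK12] showed that the final clusters of a one-dimensional version of the model have length at most polynomial in $w$. In higher dimensions, the rigorous results of [BEL15, IKLZ17, OF18] concern agents whose tolerance threshold differs from $1/2$. Barret and Torri [BT23] derived a hydrodynamic limit for a version with additional spontaneous moves.

The closest work to ours is that of Holden and Sheffield [HS20]. They showed that, up to times of order $w^{-N/2}$, the model follows an integro-differential equation with Gaussian initial data. They proved this on the torus and on the line, and conjectured that the equation is also well posed on $\mathbb R^N$. For $N=1$ and $M=2$ they also obtained the scaling limit of the final configuration. Their Section 4 asks for the final configuration in three further cases:

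1. the torus with $N\ge2$;
2. the lattice $\mathbb Z^N$ with $N\ge2$;
3. one dimension with $M\ge3$, where they conjecture a limit made of intervals longer than $1$.

We settle the first case for $M=2$ and the third on $\mathbb Z$, and we prove the well-posedness conjecture.

Stripes are familiar from simulations of the zero-temperature nearest-neighbor Ising model on the two-dimensional torus [SKR02]. In three dimensions such simulations end in sponge-like states [OKR11]. In the long-range limit studied here, only flat interfaces survive, in every dimension.

### 1.2 Overview

As in [HS20], we first study the continuum equation and then transfer the conclusions to the lattice.

Uniqueness of solutions rests on a bound for the time a Gaussian process spends near the graph of an arbitrary Lipschitz function. Such bounds are due to Bass and Burdzy [BB01, BB23] for Brownian motion and to [HS20] for fields. We need a version with finite moments and a gain on short intervals, and we prove it by a direct recursion over scales.

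The continuum equation is a form of fictitious play in a game with identical interests. The usual potential for such games [MS96] shows that time averages of a solution accumulate only at equilibria. The difficulty is to exclude the many equilibria that are curved, mixed or degenerate. For finite potential games there are generic convergence results [SMK18], but our game is neither finite nor generic.

For $M=2$ we compare two solutions whose initial data differ by a constant. Their interfaces stay a positive distance apart. We translate one limiting equilibrium until it touches the other, in the manner of the sliding method of Berestycki and Nirenberg [BN91], and show that contact forces a flat interface. Constant perturbations are also used in [HS20]. The idea that only countably many members of an ordered family can be exceptional goes back to Hirsch [Hir88].

For $M\ge3$ the equation is not monotone, which is the obstacle identified in [HS20]. We show that in one dimension it becomes monotone after a finite time, for an order that depends on the limit. A dimension count then shows that degenerate limits arise only from a Gaussian null set of initial data.

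### 1.3 The Schelling model

Fix integers $N\ge1$, $M\ge2$ and $R\ge3$. Let $V$ be $\mathbb R$ or $\mathcal S=\mathbb R/R\mathbb Z$. Correspondingly, the set of nodes is $\mathbb Z^N$ or $(\mathbb Z/Rw\mathbb Z)^N$. We regard functions on a torus as periodic functions.

Let $\mathcal N\subset(-1,1)^N$ be an open set containing $0$. Write $\lambda$ for Lebesgue measure and $\omega=(1,0,\dots,0)$. We assume that there are $c,C>0$ such that, for $0<r\le1$,
$$\lambda\{x:\operatorname{dist}(x,\partial\mathcal N)\le r\}\le Cr,\qquad \lambda\Big((\mathcal N+r\omega)\setminus\bigcup_{s\le0}(\mathcal N+s\omega)\Big)\ge cr. \tag{1.1}$$
Both conditions hold for every convex $\mathcal N$, and so for all $\ell^p$ balls. The second is assumed in [HS20]. The first is somewhat stronger than the bound on the Minkowski dimension of $\partial\mathcal N$ assumed there.

The neighborhood of a node $i$ is $\mathfrak N(i)=\{j:(j-i)/w\in\mathcal N\}$. The initial opinions $X(i,0)$ are independent and uniform in $\{1,\dots,M\}$. Each node has an independent Poisson clock of rate one. When it rings, the node keeps its opinion if that opinion is among the most frequent in $\mathfrak N(i)$. Otherwise it adopts one of the most frequent opinions uniformly at random. We write $X(i,t)$ for the opinion at time $t$.

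### 1.4 Main results

Let $\mathbf e_1,\dots,\mathbf e_M$ be the standard basis of $\mathbb R^M$ and let $\mathbf c=(1/M,\dots,1/M)$. The normalized bias function is
$$Y^w(x,t)=w^{-N/2}\sum_{j\in\mathfrak N(\lfloor wx\rfloor)}\big(\mathbf e_{X(j,\,tw^{-N/2})}-\mathbf c\big).$$

**Theorem 1.1.** *Let $N\ge1$, $M\ge2$, and $V=\mathbb R$ or $V=\mathcal S$. The models for different $w$ can be coupled so that almost surely $Y^w$ converges, uniformly on compact subsets of $V^N\times\mathbb R_+$, to the continuum Schelling model $Y$ of Theorem 2.1.*

The new case is $V=\mathbb R$ with $N\ge2$.

For the remaining results, $\mathcal N$ is convex and symmetric about $0$. Put $h(q)=\sup_{\xi\in\mathcal N}q\cdot\xi$. A *slab* with normal $q\in\mathbb Z^N\setminus\{0\}$ is a set $\{x:a\le q\cdot x\le a'\}$. Its *thickness* is $(a'-a)/h(q)$.

A function $v:\mathbb R^N\to\{\mathbf e_1,\dots,\mathbf e_M\}$ is a *stripe pattern* if $\mathbb R^N$ is tiled by parallel slabs of thickness at least $1$, called stripes, such that $v$ is constant inside each stripe and differs on adjacent stripes. The pattern is *strict* if every stripe has thickness greater than $1$. Constant functions also count as strict patterns, with the single stripe $\mathbb R^N$.

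Let $\mathcal A(v)=(A_1,\dots,A_M)$, where $A_m$ is the union of the stripes of opinion $m$. The final configuration of the discrete model is recorded by
$$\mathcal A^w=(A^w_1,\dots,A^w_M),\qquad A^w_m=\{j/w:\ X(j,t)=m\text{ for all large }t\}.$$
We give closed subsets of $V^N$ the topology of local Hausdorff convergence.

**Theorem 1.2.** *Let $V=\mathcal S$, $M=2$ and $N\ge1$, and let $\mathcal N$ be convex and symmetric. Then $\mathcal A^w$ converges in law to $\mathcal A(v)$, where $v$ is a random strict stripe pattern on $\mathcal S^N$.*

*Every strict stripe pattern on $\mathcal S^N$ is in the support of the limit. Consensus has positive probability. For a primitive vector $q\in\mathbb Z^N$, a nonconstant pattern with normal $q$ has positive probability if and only if $2h(q)<R$.*

For the cube $\mathcal N=(-1,1)^N$, the last condition reads $2\|q\|_1<R$.

**Theorem 1.3.** *Let $N=1$, $\mathcal N=(-1,1)$ and $M\ge2$.*

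*(a) On $\mathbb Z$, $\mathcal A^w$ converges in law to $\mathcal A(v)$ for a random strict stripe pattern $v$. Almost surely all stripes of $v$ are bounded intervals of length greater than $1$.*

*(b) On the circle, in the coupling of Theorem 1.1, there is an event of probability at least $1-Ce^{-cR}$ on which $\mathcal A^w$ converges in probability to $\mathcal A(v)$ for a strict stripe pattern $v$. The constants $c,C>0$ depend only on $M$.*

In both theorems $v$ is the long-time limit of the continuum model, and so is a function of its Gaussian initial data.

### 1.5 Notation

- We write $a\preceq b$ if $a\le Cb$ for a constant $C$ depending only on fixed parameters.
- We use the Euclidean norm on $\mathbb R^N$ and the maximum norm on $\mathbb R^M$. The length of an interval $I$ is $|I|$.
- $\Delta\subset\mathbb R^M$ is the set of probability vectors, and $H=\{y\in\mathbb R^M:\sum_m y_m=0\}$.
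- Opinion $m$ *leads* $y\in\mathbb R^M$ if $y_m>y_{m'}$ for all $m'\ne m$. The difference between the two largest coordinates of $y$ is $\operatorname{gap}(y)$.
- $\beta(y)$ is the set of $u\in\Delta$ supported on the maximal coordinates of $y$. These are the maximizers of $u\cdot y$ over $\Delta$.
- $Kf(x)=\int_{x+\mathcal N}f\,d\lambda$. By (1.1), $Kf$ is Lipschitz with constant $\preceq\|f\|_\infty$.
- $\operatorname{supp}$ denotes essential support.

## 2 The continuum Schelling model

Let $\mathcal U$ be the set of measurable maps $u:V^N\times\mathbb R_+\to\Delta$. With the weak\* topology of $L^\infty$ it is compact and metrizable. Put
$$\mathcal Iu(\cdot,t)=\int_0^tK\big(u(\cdot,s)-\mathbf c\big)\,ds.$$
A *solution* with continuous initial data $b:V^N\to H$ is a pair $(Y,u)$ with $u\in\mathcal U$ and
$$Y=b+\mathcal Iu,\qquad u(x,t)\in\beta(Y(x,t))\ \text{ for a.e. }(x,t). \tag{2.1}$$

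Let $W$ be $M^{-1/2}$ times a standard $H$-valued white noise on $V^N$, and let $B$ be the continuous version of $x\mapsto W(x+\mathcal N)$. Thus
$$\operatorname{Cov}(B_m(x),B_{m'}(x'))=\big(M^{-1}1_{m=m'}-M^{-2}\big)\,\lambda\big((x+\mathcal N)\cap(x'+\mathcal N)\big).$$

**Theorem 2.1.** *Every continuous $b$ admits a solution. The set $\mathcal G$ of data with exactly one solution is Borel, and on $\mathcal G$ the solution depends continuously on the data. Almost surely $B\in\mathcal G$, and the solution with data $B$ satisfies $\lambda\{x:\operatorname{gap}(Y(x,t))=0\}=0$ for all $t$.*

We call the solution with data $B$ the continuum Schelling model. By the last assertion it satisfies the equation of [HS20],
$$\partial_tY_m(x,t)=\int_{x+\mathcal N}\big(1_{m\text{ leads }Y(x',t)}-M^{-1}\big)\,dx'.$$

The Cameron–Martin theorem gives the following fact.

**(CM)** For $f\in L^2(V^N;H)$, the laws of $B$ and $B+Kf$ are mutually absolutely continuous.

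In particular, suppose each opinion $m$ leads $Kf$ on a compact set $D_m$, possibly empty. Then with positive probability each $m$ leads $B$ on $D_m$, because this holds for $B+sKf$ when $s$ is large.

### 2.1 Occupation times near Lipschitz graphs

The next lemma uses two observations of [BB01]: occupation densities vary little between nearby levels, and few short time intervals contribute to them.

**Lemma 2.2.** *Let $(G(s))_{0\le s\le1}$ be a continuous centered Gaussian process adapted to a filtration $(\mathcal F_s)$. Suppose that for $r<s$ we have $\mathbb E(G(s)-G(r))^2\preceq s-r$, and that the conditional law of $G(s)$ given $\mathcal F_r$ is Gaussian with variance $\succeq s-r$. For each $L>0$ there is a measurable function $\Lambda$ of $G$, with all moments finite, such that*
$$\lambda\{s\in I:|G(s)-f(s)|\le\delta\}\le\Lambda|I|^{1/3}\delta$$
*for all intervals $I\subset[0,1]$, all $L$-Lipschitz functions $f$ and all $\delta>0$.*

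*Proof.* Let $\phi_k(a)=4^k(1-4^k|a|)_+$ and $\psi_k=\phi_k-\phi_{k-1}$. Then $\int\psi_k=0$ and $\int|\psi_k|\le2$. The function $\psi_k$ vanishes for $|a|\ge4^{1-k}$ and has Lipschitz constant at most $2\cdot16^k$. A *$k$-cell* is an interval $[j8^{-k},(j+1)8^{-k}]\subset[0,1]$.

*Step 1: one cell and one level.* A Gaussian density of variance $\succeq s-r$ is $\preceq(s-r)^{-1/2}$, and its derivative has absolute value $\preceq(s-r)^{-1}$. Hence
$$\mathbb E\big[|\psi_k(G(s)-a)|\,\big|\,\mathcal F_r\big]\preceq(s-r)^{-1/2},$$
$$\big|\mathbb E[\psi_k(G(s)-a)\,|\,\mathcal F_r]\big|\preceq\min\{(s-r)^{-1/2},4^{-k}(s-r)^{-1}\}\le2^{-k}(s-r)^{-3/4}.$$
On a $k$-cell $[s_0,s_1]$ put $A_r=\int_{s_0}^r\psi_k(G(s)-a)\,ds$. Expanding the square and conditioning on the earlier of the two times gives
$$\mathbb E[(A_{s_1}-A_r)^2\,|\,\mathcal F_r]\le\sigma^2,\qquad \sigma^2=C\,2^{-k}(8^{-k})^{3/4}=C\,2^{-13k/4}.$$
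The same bound holds at stopping times, by approximating them from above by stopping times with finitely many values. So $\mathbb E[(A_{\tau'}-A_\tau)^2\,|\,\mathcal F_\tau]\le4\sigma^2$ for stopping times $\tau\le\tau'$. Each successive displacement of $A$ by $4\sigma$ therefore has conditional probability at most $1/4$, and
$$\mathbb P\big[|A_{s_1}|\ge4j\sigma\big]\le4^{-j},\qquad j\in\mathbb N. \tag{2.2}$$

*Step 2: good scales.* Call $k$ good if every $k$-cell $D$ satisfies
$$\sup_{a\in\mathbb R}\Big|\int_D\psi_k(G-a)\Big|\le2^{-1.6k},\qquad \operatorname{osc}_DG\le2^{-1.45k}. \tag{2.3}$$
By Kolmogorov's criterion, $\|G\|_\infty$ and the Hölder norm of $G$ of order $0.49$ have all moments. This controls the second condition.

The integral in the first condition is $2^{k+1}$-Lipschitz in $a$. When $\|G\|_\infty\le2^k$, it therefore suffices to check that condition, with half the bound, at $O(2^{4k})$ levels spaced $8^{-k}$ apart. Since $13/8>1.6$, (2.2) and a union bound apply.

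Thus $\mathbb P[k\text{ is not good}]=O(2^{-pk})$ for every $p$. Let $k_0\ge1$ be the least integer such that all $k\ge k_0$ are good. Then $8^{k_0}$ has all moments.

*Step 3: the recursion.* Fix $k_1\ge k_0$ and a $k_1$-cell $I$. Let $\Theta_k=\sup_f\int_I\phi_k(G-f)$, where $f$ ranges over all $L$-Lipschitz functions. Then $\Theta_{k_1}\le4^{k_1}|I|=|I|^{1/3}$.

The class of functions $f$ is invariant under adding constants. Covering $[-\delta,\delta]$ by intervals of length $4^{-k}$, we get
$$\lambda\{s\in I:|G-f|\le\delta\}\le6\delta\,\Theta_k\qquad\text{for }\delta\ge4^{-k}. \tag{2.4}$$

Let $k>k_1$. On each $k$-cell let $\bar f$ be the value of $f$ at the left endpoint. Then
$$|\psi_k(G-f)-\psi_k(G-\bar f)|\le2L\,2^k\,1_{|G-f|\le(4+L)4^{-k}}.$$
By (2.4), the integral of the right side over $I$ is $\preceq2^{-k}\Theta_{k-1}$.

A $k$-cell contributes to $\int_I\psi_k(G-\bar f)$ only if $|G-f|\le(5+L)2^{-1.45k}$ on the whole cell. By (2.4), the number of such cells is $\preceq8^k2^{-1.45k}\Theta_{k-1}$. By (2.3), each contributes at most $2^{-1.6k}$. Hence
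$$\Theta_k\le(1+C2^{-k/20})\,\Theta_{k-1}.$$
It follows that $\Theta_k\preceq|I|^{1/3}$ for all $k\ge k_1$. By (2.4), the lemma holds with a deterministic constant for cells of level at least $k_0$.

An interval $I$ with $|I|\le8^{-k_0}$ is covered by two such cells of length at most $8|I|$. A longer interval is covered by the $8^{k_0}$ cells of level $k_0$. So we may take $\Lambda=C8^{k_0}$. ∎

### 2.2 Existence and uniqueness of solutions in the whole space

**Lemma 2.3.** *Almost surely, for each $T$ there is $\Lambda_T<\infty$ with the following property. For every solution with data $B$ and all $t\le T$, $\delta\ge0$ and $z\in\mathbb Z^N$,*
$$\lambda\{x\in z+[0,1]^N:\operatorname{gap}(Y(x,t))\le\delta\}\le\Lambda_T(1+|z|)^{1/2}\delta.$$
*If $N=1$ and $x$ is restricted to an interval $I\subset z+[0,1]$, the right side may be multiplied by $|I|^{1/3}$.*

*Proof.* For $m\ne m'$ and $t\le T$, the function $(Y_m-Y_{m'})(\cdot,t)$ is $B_m-B_{m'}$ plus a $CT$-Lipschitz function. The law of $B$ on a unit cube depends neither on the cube nor on $V$.

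Let $G(s)=(B_m-B_{m'})(x+s\omega)$, and let $\mathcal F_s$ be generated by the white noise in $\bigcup_{0\le r\le s}(x+r\omega+\mathcal N)$. By (1.1), the hypotheses of Lemma 2.2 hold. Integrate its conclusion over $x$ in a face of the cube, and sum over $m\ne m'$. This gives the claimed bounds with a constant $\Lambda_{T,z}$ whose moments are finite and independent of $z$. By Borel–Cantelli, $\sup_z(1+|z|)^{-1/2}\Lambda_{T,z}<\infty$. ∎

**Lemma 2.4.** *Let $b$ be continuous and $u^n\in\mathcal U$. Let $Y^n$ be functions such that $u^n\in\beta(Y^n)$ a.e. and $Y^n-b-\mathcal Iu^n\to0$ locally uniformly. Then along a subsequence $u^n\to u$ in $\mathcal U$ and $Y^n\to Y$ locally uniformly, where $(Y,u)$ is a solution with data $b$.*

*Proof.* Pass to a subsequence with $u^n\to u$. The functions $\mathcal Iu^n$ are locally equi-Lipschitz and converge pointwise. So $Y^n\to Y:=b+\mathcal Iu$ locally uniformly. On any compact subset of the open set $\{Y_m<\max_{m'}Y_{m'}\}$ we have $u^n_m=0$ a.e. for large $n$. Hence $u_m=0$ a.e. on that open set. ∎

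*Proof of Theorem 2.1.* Define $u^n$ recursively in time by $u^n(x,t)=\mathbf e_m$, where $m$ is the first maximal coordinate of
$$Y^n(x,t)=b(x)+\mathcal Iu^n(x,\lfloor nt\rfloor/n).$$
Lemma 2.4 then gives a solution. The same lemma shows that the diameter in $\mathcal U$ of the set of solutions is upper semicontinuous in $b$. So $\mathcal G$ is Borel, and by the lemma again the solution is continuous on $\mathcal G$.

Let $(Y,u)$ and $(Y',u')$ be solutions with data $B$. For a.e. $(x,t)$,
$$u(x,t)\ne u'(x,t)\quad\Longrightarrow\quad\operatorname{gap}(Y(x,t))\le2|Y(x,t)-Y'(x,t)|. \tag{2.5}$$
Let $d_n(t)$ be the supremum of $|Y-Y'|(\cdot,t)$ over $[-n,n]^N$. Lemma 2.3 and (2.5) give a random finite $\Lambda$ such that
$$d_n(t)\le\Lambda(n+1)^{1/2}\int_0^td_{n+1}(s)\,ds,\qquad t\le T,\ n\in\mathbb N.$$
Also $d_n(t)\le2^NT$. After $j$ iterations we obtain
$$d_n(t)\le2^NT\,(\Lambda T)^j\,\frac{\sqrt{(n+j)!}}{j!},$$
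which tends to $0$ as $j\to\infty$. Thus $Y=Y'$. Lemma 2.3 with $\delta=0$ shows that ties have measure zero, and so $u=u'$ a.e. ∎

### 2.3 Slabs and equilibria

For the rest of Section 2, $\mathcal N$ is convex and symmetric, and either $V=\mathcal S$ or $N=1$. Every slab then has compact image in $V^N$.

For a solution $(Y,u)$ put $\bar u(t)=t^{-1}\int_0^tu(\cdot,s)\,ds$. A *limit point* of the solution is a weak\* limit $v$ of $\bar u(t_n)$ along a sequence $t_n\to\infty$. By (2.1),
$$Y(\cdot,t_n)/t_n\to Kv-\lambda(\mathcal N)\mathbf c\quad\text{locally uniformly}. \tag{2.6}$$

We say that $Y$ *settles* on a strict stripe pattern $v$ if the following holds for each slab $S$ in the interior of a stripe: the opinion of that stripe leads $Y(\cdot,t)$ on $S$ for all large $t$.

**Lemma 2.5.** *Let $S$ be a slab of thickness $\theta\ge1$.*

*(a) For $x\in S$, at least half of the volume of $x+\mathcal N$ lies in $S$. More than half does if $\theta>1$ and $x$ is interior to $S$.*

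*(b) If $m$ leads $Y(\cdot,t_0)$ on $S$, then it does so at all later times.*

*(c) Suppose $\theta>1$ and some limit point equals $\mathbf e_m$ a.e. on $S$. Then on each slab in the interior of $S$, opinion $m$ leads $Y(\cdot,t)$ for all large $t$. Hence every limit point equals $\mathbf e_m$ a.e. on $S$.*

*Proof.* (a) Let $q$ be the normal of $S$ and let $\xi$ be uniform in $\mathcal N$. The density of $q\cdot\xi/h(q)$ is even, and it is unimodal by the Brunn–Minkowski inequality. So $F(s)=\mathbb P[0\le q\cdot\xi\le s\,h(q)]$ is concave, with $F(0)=0$ and $F(1)=1/2$. Hence $F(s)\ge\frac12\min(s,1)$. The fraction of $x+\mathcal N$ lying in $S$ is $F(s)+F(\theta-s)$, where $s\in[0,\theta]$ is the depth of $x$ in $S$. Both claims follow.

(b) As long as $m$ leads on $S$, we have $u=\mathbf e_m$ there. By (a), $K(u_m-u_{m'})\ge0$ on $S$, so $Y_m-Y_{m'}$ is nondecreasing on $S$. By compactness the lead is never lost.

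(c) We may enlarge the inner slab to have thickness at least $1$. By (a), $m$ leads $Kv$ on it, where $v$ is the limit point. Now apply (2.6) and (b). ∎

By (c), $Y$ settles on a strict pattern $v$ if and only if $v$ is a limit point, and in that case $\bar u(t)\to v$.

Call a measurable $v:\mathcal S^N\to\Delta$ an *equilibrium* if $v\in\beta(Kv)$ a.e. Since $Kv$ is continuous, this means that
$$(Kv)_m=\max_{m'}(Kv)_{m'}\quad\text{on }\operatorname{supp}v_m,\text{ for every }m. \tag{2.7}$$

**Lemma 2.6.** *On a torus, every limit point of a solution is an equilibrium.*

*Proof.* Let
$$D(v)=\int_{\mathcal S^N}\big(\max_m(Kv)_m-v\cdot Kv\big).$$
This functional is nonnegative and weak\* continuous, and it vanishes exactly at equilibria. We have $t\,\partial_t\bar u=u-\bar u$ and $u\in\beta(K\bar u+b/t)$. Since $K$ is self-adjoint,
$$t\,\frac{d}{dt}\,\frac12\int\bar u\cdot K\bar u=\int(u-\bar u)\cdot K\bar u\ \ge\ D(\bar u)-\frac{2R^N\|b\|_\infty}{t}.$$
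As $\int\bar u\cdot K\bar u$ is bounded, $\int_1^\infty D(\bar u(t))\,dt/t<\infty$. The function $D(\bar u(t))$ is Lipschitz in $\log t$, so it tends to $0$. ∎

For $N=1$, a dynamical form of the next lemma appears in [HS20, Section 2.4].

**Lemma 2.7.** *Let $q\in\mathbb R^N\setminus\{0\}$. Suppose an equilibrium $v$ equals $\mathbf e_m$ a.e. on $\{a<q\cdot x<a'\}$, where $a'-a\ge h(q)$. Then $v$ is constant, or is a stripe pattern with normal parallel to $q$.*

*Proof.* If $q$ is not parallel to an integer vector, then $q\cdot R\mathbb Z^N$ is dense in $\mathbb R$, and periodicity makes $v$ constant. So assume that $q\in\mathbb Z^N$ and that $v$ is not constant.

The image of $\bigcup_{m'\ne m}\operatorname{supp}v_{m'}$ under $x\mapsto q\cdot x$ is then nonempty, closed and periodic. Enlarge $(a,a')$ to a component of its complement. The hyperplane $\Pi=\{q\cdot x=a'\}$ now meets $\operatorname{supp}v_{m'}$ for some $m'\ne m$.

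Let $x\in\Pi\cap\operatorname{supp}v_{m'}$. The half of $x+\mathcal N$ below $\Pi$ has opinion $m$, and $(Kv)_{m'}(x)\ge(Kv)_m(x)$ by (2.7). This forces $v=\mathbf e_{m'}$ a.e. on the half above $\Pi$. Hence $\Pi\cap\operatorname{supp}v_{m'}$ is both open and closed in $\Pi$, and so equals $\Pi$.

It follows that $v=\mathbf e_{m'}$ a.e. on $\{a'<q\cdot x<a'+h(q)\}$. Repeating the argument in both directions proves the lemma. ∎

### 2.4 Long-time behavior with two opinions on the torus

The goal of this section is the following proposition.

**Proposition 2.8.** *If $V=\mathcal S$ and $M=2$, the continuum Schelling model almost surely settles on a strict stripe pattern.*

In this section we identify a vector $y\in\mathbb R^2$ with the number $y_1-y_2$. Then (2.1) becomes $Y=b+\int_0^tKu\,ds$, where $u\in[-1,1]$ and $u=\operatorname{sign}Y$ wherever $Y\ne0$. Condition (2.7) becomes
$$Kv\ge0\ \text{ on }\operatorname{supp}(1+v),\qquad Kv\le0\ \text{ on }\operatorname{supp}(1-v). \tag{2.8}$$

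Fix any continuous $b$. For each $\epsilon\in\mathbb R$ choose a solution $Y^\epsilon$ with data $b+\epsilon$.

Two solutions with strictly ordered data remain strictly ordered. Indeed, while the order holds, the functions $u$ are ordered too, so the difference of the solutions is nondecreasing. Translates of solutions are solutions, and $b$ is uniformly continuous. So for $\epsilon<\epsilon'$ there is $\rho>0$ with
$$Y^{\epsilon'}(x,t)>Y^\epsilon(x+k,t)\qquad\text{for all }x,\ t\ge0,\ |k|\le\rho. \tag{2.9}$$

**Lemma 2.9.** *If $\epsilon<\epsilon'$, then at least one of $Y^\epsilon$ and $Y^{\epsilon'}$ has a stripe pattern as a limit point.*

*Proof.* Denote the two solutions by $(Y,u)$ and $(Y',u')$. Consider the closed periodic sets
$$F(t)=\{x:Y(x,t)\ge0\},\qquad F'(t)=\{x:Y'(x,t)\le0\}.$$
If one of them is ever empty, Lemma 2.5(b) gives a constant limit point. So assume both are always nonempty.

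*Step 1: a point of contact.* Let $r(t)=\operatorname{dist}(F(t),F'(t))$ and $\ell=\liminf_{t\to\infty}r(t)$. By (2.9) and periodicity, $\rho\le r(t)\le R\sqrt N$.

Choose $t_n\to\infty$ with $r(t_n)\to\ell$. Choose $x_n\in F'(t_n)\cap[0,R]^N$ and $k_n$ with $x_n+k_n\in F(t_n)$ and $|k_n|=r(t_n)$. Along a subsequence,
$$x_n\to x_*,\qquad k_n\to k_*,\qquad\bar u(t_n)\to v,\qquad\bar u'(t_n)\to v'.$$
Here $|k_*|=\ell>0$, and $v,v'$ are equilibria by Lemma 2.6. Put $\tilde v=v(\cdot+k_*)$. By (2.6),
$$Kv'(x_*)\le0\le K\tilde v(x_*). \tag{2.10}$$

If $|k|<r(t)$, then for every $x$ either $Y'(x,t)>0$ or $Y(x+k,t)<0$. In both cases $u'(x,t)\ge u(x+k,t)$. Averaging in time gives
$$v'\ge v(\cdot+k)\quad\text{a.e., for all }|k|\le\ell, \tag{2.11}$$
where the case $|k|=\ell$ follows from continuity of translation in $L^1$. In particular $v'\ge\tilde v$.

Take a shortest segment from $F(t)$ to $F'(t)$. The open ball of radius $\rho/2$ about its midpoint misses both sets, so $u'=1$ and $u=-1$ on that ball. Elsewhere $u'\ge u$. Therefore
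$$\int_{\mathcal S^N}v'>\int_{\mathcal S^N}v=\int_{\mathcal S^N}\tilde v. \tag{2.12}$$

*Step 2: near a point of contact, $v'$ depends on one coordinate.* Let
$$\Gamma=\{x\in\mathbb R^N:Kv'(x)=K\tilde v(x)=0\},\qquad O=\Gamma+\mathcal N.$$
The set $\Gamma$ is closed, $O$ is open, and $\Gamma\subset O$. Since $v'\ge\tilde v$, (2.10) shows that $x_*\in\Gamma$. For the same reason, $v'=\tilde v$ a.e. on $O$.

Suppose $\zeta\cdot k_*<0$. Then $|k_*+s\zeta|\le\ell$ for small $s>0$, so (2.11) gives $\tilde v\ge\tilde v(\cdot+s\zeta)$ a.e. on $O$. Hence $\partial_\zeta\tilde v\le0$ on $O$ in the sense of distributions. By continuity in $\zeta$, this holds whenever $\zeta\cdot k_*\le0$.

Thus the derivatives of $\tilde v$ orthogonal to $k_*$ vanish on $O$, and the derivative along $k_*$ is nonnegative. On each convex open subset of $O$, the function $v'=\tilde v$ is therefore a nondecreasing function of $k_*\cdot x$.

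*Step 3: contact spreads along a hyperplane.* Let
$$\Sigma=\operatorname{supp}(1+v')\cap\operatorname{supp}(1-v'),\qquad\Gamma_0=\Sigma\cap O.$$
On a connected open set that misses $\Sigma$, the function $v'$ is a.e. equal to $1$ or a.e. equal to $-1$. Since $Kv'(x_*)=0$, the set $x_*+\mathcal N$ must meet $\Sigma$. So $\Gamma_0\ne\emptyset$.

Let $x\in\Gamma_0$. The equilibria $v'$ and $\tilde v$ agree near $x$. Applying (2.8) to both gives $x\in\Gamma$. Hence $\Gamma_0=\Sigma\cap\Gamma$, which is closed. Moreover $x+\mathcal N\subset O$, so by Step 2 the set $\Gamma_0$ contains a relative neighborhood of $x$ in the hyperplane $x+k_*^\perp$. By connectedness it contains the whole hyperplane.

Thus $\Gamma_0=\{x:k_*\cdot x\in Z\}$ for a nonempty closed set $Z\subset\mathbb R$. If $Z=\mathbb R$, then $O=\mathbb R^N$ and $v'=\tilde v$, contradicting (2.12). So some $s_0\in Z$ is an endpoint of a component of $\mathbb R\setminus Z$.

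The convex set $\{|k_*\cdot x-s_0|<h(k_*)\}$ lies in $\Gamma_0+\mathcal N\subset O$. On it, $v'(x)=f(k_*\cdot x)$ with $f$ nondecreasing. Suppose the component lies to the right of $s_0$. Then $f$ is identically $1$ or identically $-1$ just to the right of $s_0$. The value $-1$ would force $f=-1$ to the left as well, contradicting $s_0\in Z$. So $f=1$ on $(s_0,s_0+h(k_*))$.

If the component lies to the left, then likewise $f=-1$ on $(s_0-h(k_*),s_0)$. In either case Lemma 2.7 shows that $v'$ is a stripe pattern. ∎

**Lemma 2.10.** *For all but countably many $\epsilon$, the solution $Y^\epsilon$ settles on a strict stripe pattern.*

*Proof.* By Lemma 2.9, at most one $Y^\epsilon$ has no stripe pattern among its limit points. Suppose $Y^\epsilon$ has such a limit point $v$ but does not settle. Then $v$ has a stripe $S$ of thickness exactly $1$.

Let $\epsilon'>\epsilon$. By (2.9), $Y^{\epsilon'}$ has a limit point $v'$ that equals $1$ on the $\rho$-neighborhood of every positive stripe of $v$. By Lemmas 2.6 and 2.7, $v'$ is constant or a stripe pattern parallel to $v$. Every negative stripe of $v'$ has thickness at least $1$ and lies in the interior of a negative stripe of $v$. So none of them meets $S$.

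Thus $v'=1$ on a slab containing $S$ in its interior, whatever the sign of $v$ on $S$. By Lemma 2.5(c), $Y^{\epsilon'}(\cdot,t)>0$ on $S$ for all large $t$. Symmetrically, for each $\epsilon''<\epsilon$ we have $Y^{\epsilon''}(\cdot,t)<0$ on $S$ for all large $t$.

Assign to $\epsilon$ a point $x\in S\cap\mathbb Q^N$. Two values of $\epsilon$ cannot receive the same point: for any value between them, the solution at $x$ would be both eventually positive and eventually negative. ∎

*Proof of Proposition 2.8.* Let $\mathcal B\subset\mathcal G$ be the Borel set of data whose solution does not settle. By Lemma 2.10, the set $\{\epsilon:B+\epsilon\in\mathcal B\}$ is countable. By Fubini's theorem, $\mathbb P[B+\epsilon\in\mathcal B]=0$ for some $\epsilon$. On the torus, constants have the form $Kf$ with $f\in L^2$. So (CM) gives $\mathbb P[B\in\mathcal B]=0$. ∎

### 2.5 Long-time behavior with many opinions in one dimension

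In this section $N=1$ and $\mathcal N=(-1,1)$, and $M$ is arbitrary.

**Proposition 2.11.** *On $\mathbb R$, the continuum Schelling model almost surely settles on a strict stripe pattern with bounded stripes. On $\mathcal S$, it settles on a strict stripe pattern with probability at least $1-Ce^{-cR}$.*

Call an integer $a$ an *anchor* for $b$ if opinion $1$ leads $b$ on $[a-2,a+2]$. By Lemma 2.5(b), $u=\mathbf e_1$ on this interval at all times. Fix integers $a<a'$, with $a'-a\le R-1$ if $V=\mathcal S$, and put $J=[a,a']$.

The first lemma is close to a result that [HS20, Section 2.4] prove for all $M$.

**Lemma 2.12.** *If $a$ and $a'$ are anchors, then $\bar u(t)$ converges weak\* on $[a-2,a'+2]$. The limit is a step function with values in $\{\mathbf e_1,\dots,\mathbf e_M\}$, and its jumps are at mutual distance at least $1$.*

*Proof.* Glue the ends of $[a-2,a'+2]$ to form a circle. Keep $u$, keep $b$ on $J$, and interpolate $b$ linearly on the remaining arc. The function $b+\mathcal Iu$ on this circle agrees with $Y$ on $J$, and opinion $1$ leads it on the remaining arc. So it is a solution on the circle.

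By Lemmas 2.6 and 2.7, all its limit points are stripe patterns. By Lemma 2.5(c), they all have the same stripes of length greater than $1$, and there is at least one such stripe. The rest of the circle is tiled by stripes of length exactly $1$. Hence there are only finitely many limit points. The set of limit points of a continuous path in a compact metric space is connected, so there is only one. ∎

It remains to exclude two jumps at distance exactly $1$. We divide the data for which this happens into countably many classes.

Suppose $a$ and $a'$ are anchors for $b\in\mathcal G$, and that the limit $v$ has jumps $x_1<\dots<x_k$ in $J$, with
$$x_{i+1}-x_i=1\quad\text{for some }1\le i<k. \tag{2.13}$$
Put $x_0=a-2$ and $x_{k+1}=a'+2$, and let $m_j$ be the opinion of $v$ on $(x_j,x_{j+1})$. Define
$$c_0=a,\qquad c_k=a',\qquad c_j=\tfrac1{10}\lfloor5(x_j+x_{j+1})\rfloor\quad(0<j<k).$$
The intervals $C_j=[c_{j-1},c_j]$ tile $J$. Each has length at least $1$ and contains $x_j$ at distance at least $0.4$ from its ends.

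Suppose $\operatorname{dist}(x,C_j)\le0.1$. Then $x\in(x_{j-1},x_{j+1})$, and the part of $(x-1,x+1)$ outside $(x_{j-1},x_{j+1})$ has length at most $0.7$. So $(Kv)_m(x)\le0.7$ for $m\notin\{m_{j-1},m_j\}$, while $\max_m(Kv)_m(x)\ge1$. By (2.6) there is an integer $T\ge1$ such that
$$\text{for }t\ge T\text{ and }\operatorname{dist}(x,C_j)\le0.1,\text{ only }m_{j-1}\text{ and }m_j\text{ can be maximal in }Y(x,t). \tag{2.14}$$

When $b=B$, Lemma 2.3 almost surely gives an integer $\Lambda$ such that
$$\lambda\{x\in I:\operatorname{gap}(Y(x,t))\le2\delta\}\le\Lambda|I|^{1/3}\delta \tag{2.15}$$
for all $t\le T$, all $\delta\ge0$ and all intervals $I\subset J$.

There are countably many choices of $(k,i,(c_j),(m_j),T,\Lambda)$. Fix one. Let $\mathcal B$ be the Borel set of all $b\in\mathcal G$ that have anchors $a,a'$, give rise to these $k,(c_j),(m_j)$, and satisfy (2.13)–(2.15) with these $i,T,\Lambda$. We will show that $\mathbb P[B\in\mathcal B]=0$.

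Let
$$\nu_j=(-1)^j(\mathbf e_{m_j}-\mathbf e_{m_{j-1}}),$$
and let $\nu$ equal $\nu_j$ on $C_j$ and $0$ off $J$. Then
$$\nu_j\cdot\nu_j=2,\qquad\nu_j\cdot\nu_{j+1}=1+1_{m_{j-1}=m_{j+1}}>0.$$
Since every $C_j$ has length at least $1$, nonadjacent ones do not interact. Thus, for any bounded measurable $\alpha\ge0$,
$$\nu_j\cdot K(\alpha\nu)\ge0\quad\text{and}\quad\nu_j\cdot K\nu\ge2\qquad\text{on }C_j. \tag{2.16}$$

**Lemma 2.13.** *Let $Y,Y'$ be the solutions with data $b,b'\in\mathcal B$. There exist $j$ and $x\in C_j$ with $\nu_j\cdot(Y'-Y)(x,T)\le0$.*

*Proof.* Suppose not. Write $Y^\theta=Y(\cdot+\theta,\cdot)$ and $u^\theta=u(\cdot+\theta,\cdot)$. For all small $|\theta|\le0.1$, the inequality
$$\nu_j\cdot(Y'-Y^\theta)>0\quad\text{on }C_j,\text{ for every }j, \tag{2.17}$$
holds at time $T$.

For $t\ge T$, (2.14) shows that $u'-u^\theta=\alpha\nu$ on $J$ for a scalar function $\alpha$. Because of the anchors, $u'=u^\theta$ on the rest of $[a-1,a'+1]$. By the definition of $\beta$,
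$$(u'-u^\theta)\cdot(Y'-Y^\theta)\ge0.$$
So $\alpha\ge0$ as long as (2.17) holds. By (2.16), the left side of (2.17) is then nondecreasing in time. Hence (2.17) holds, and $\alpha\ge0$, for all $t\ge T$.

Let $v'$ be the limit for $b'$, with jumps $x_j'$. Averaging in time shows that $v'-v(\cdot+\theta)$ is a nonnegative multiple of $\nu$ on $J$. On $C_j$ this difference equals
$$(\mathbf e_{m_j}-\mathbf e_{m_{j-1}})\big(1_{x>x_j'}-1_{x>x_j-\theta}\big).$$
So $(-1)^j(x_j-\theta-x_j')\ge0$. Since $\theta$ may have either sign, $(-1)^j(x_j-x_j')>0$ for every $j$. But (2.13) for both solutions gives $x_i-x_i'=x_{i+1}-x_{i+1}'$, a contradiction. ∎

**Lemma 2.14.** *We have $\mathbb P[B\in\mathcal B]=0$.*

*Proof.* Write $\|\cdot\|$ for the supremum norm on $J$. Choose a multiple $n$ of $10$ with
$$2\Lambda Te^{2\Lambda T}n^{-1/3}\le\tfrac16.$$
Let $E$ be the finite-dimensional space of functions $Kf|_J$, where $f$ is $H$-valued, supported in $J$, and constant on each interval of the mesh $n^{-1}\mathbb Z$. For each $\varphi\in E$ choose such an $f_\varphi$, linearly in $\varphi$. When $V=\mathcal S$, extending $f$ periodically does not change $Kf|_J$, because $a'-a\le R-1$. The function $g=K\nu|_J$ is a nonzero element of $E$, and $\|g\|\le2$.

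Let $P$ denote piecewise linear interpolation on the mesh. If $\bar f$ is obtained by averaging $f$ over mesh intervals, then $PKf=K\bar f$. So $P$ fixes $E$, and it maps $Kf|_J$ into $E$ for every bounded $H$-valued $f$ supported in $J$.

Suppose $b,b'\in\mathcal B$ and $\varphi=(b'-b)|_J\in E$. Put $Z_t=(Y'-Y)(\cdot,t)|_J$ and $d(t)=\|Z_t\|$. On $[a-1,a'+1]\setminus J$ we have $u'=u$. Hence $PZ_T\in E$. We claim that
$$\operatorname{dist}(PZ_T,\mathbb Rg)\ge\tfrac16e^{-2\Lambda T}\|\varphi\|. \tag{2.18}$$

The implication (2.5) holds for any two solutions. With (2.15) it gives, for a.e. $t\le T$ and every interval $I\subset J$,
$$\int_I|u'-u|(x,t)\,dx\le\Lambda|I|^{1/3}d(t). \tag{2.19}$$
So $d$ is Lipschitz with $|d'|\le2\Lambda d$ a.e. Gronwall's inequality, run backwards from $T$, gives $d(t)\le e^{2\Lambda T}d(T)$ for $t\le T$. In particular $\|\varphi\|\le e^{2\Lambda T}d(T)$.

By (2.19) again, $K(u'-u)(\cdot,t)$ oscillates by at most $2\Lambda n^{-1/3}d(t)$ on each mesh interval in $J$. Since $P\varphi=\varphi$, our choice of $n$ gives
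$$\|Z_T-PZ_T\|\le d(T)/6. \tag{2.20}$$

Let $s\ge0$. At the point supplied by Lemma 2.13, (2.16) gives $\nu_j\cdot(sg-Z_T)\ge2s$. So $\|Z_T-sg\|\ge s$. Exchanging $b$ and $b'$ gives $\|Z_T-sg\|\ge|s|$ for $s<0$ as well. Therefore, for all real $s$,
$$d(T)\le\|Z_T-sg\|+2|s|\le3\|Z_T-sg\|.$$
With (2.20), this gives $\operatorname{dist}(PZ_T,\mathbb Rg)\ge d(T)/6$, which proves (2.18).

Now fix a realization of $B$, and let $E_0=\{\varphi\in E:B+Kf_\varphi\in\mathcal B\}$. For $\varphi\in E_0$ write $Y^\varphi$ for the corresponding solution. If $E_0$ is nonempty, fix $\varphi_0\in E_0$ and define
$$\Psi:E_0\to E/\mathbb Rg,\qquad\Psi(\varphi)=P(Y^\varphi-Y^{\varphi_0})(\cdot,T)\bmod g.$$
By (2.18), $\Psi$ is injective with Lipschitz inverse. So $E_0$ is a Lipschitz image of a subset of a space of dimension $\dim E-1$. It therefore has Lebesgue measure zero in $E$.

By Fubini's theorem, $\mathbb P[B+Kf_\varphi\in\mathcal B]=0$ for some $\varphi$. The lemma follows from (CM). ∎

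*Proof of Proposition 2.11.* Take a union over the countably many classes $\mathcal B$ and pairs $a<a'$. By Lemmas 2.12 and 2.14, almost surely the following holds. Whenever $a$ and $a'$ are anchors, $\bar u(t)$ converges on $[a-2,a'+2]$ to a step function whose jumps are more than $1$ apart.

By (CM), a given opinion leads $B$ on $[-3,2]$ with probability $p>0$. This probability is the same on $\mathbb R$ and on all circles with $R\ge7$. Translates of this event are independent when the corresponding intervals are at distance at least $2$.

On $\mathbb R$, each opinion therefore leads $B$ on intervals of length $5$ arbitrarily far to the left and to the right. These intervals keep their opinions by Lemma 2.5(b), and those of opinion $1$ provide anchors. So $\bar u(t)$ converges to a strict pattern with bounded stripes.

On $\mathcal S$, with probability at least $1-(1-p)^{\lfloor R/7\rfloor}$, opinion $1$ leads $B$ on $[a-3,a+2]$ for some integer $a$. Then $a$ and $a'=a+R-1$ are anchors, so $\bar u(t)$ converges on the whole circle to a strict pattern.

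In both cases $Y$ settles by Lemma 2.5(c). ∎

## 3 The discrete Schelling model

### 3.1 The early phase on the full lattice

*Proof of Theorem 1.1.* We first treat the initial data. The finite-dimensional distributions of $Y^w(\cdot,0)$ converge to those of $B$ by the central limit theorem. For $x,x'\in w^{-1}\mathbb Z^N$, (1.1) shows that $\mathfrak N(wx)$ and $\mathfrak N(wx')$ differ in $\preceq w^N|x-x'|$ nodes. Hence
$$\mathbb E|Y^w(x,0)-Y^w(x',0)|^p\le C_p|x-x'|^{p/2}$$
for all $p\ge2$. By Kolmogorov's criterion, the multilinear interpolation $b^w$ of these lattice values converges in law to $B$. Also $Y^w(\cdot,0)-b^w\to0$ locally uniformly in probability.

Let $u^w(x,t)\in\Delta$ be the law of the opinion that node $\lfloor wx\rfloor$ would choose if its clock rang at time $tw^{-N/2}$. Then $u^w\in\beta(Y^w)$. In unscaled time, the drift of $\mathbf e_{X(j,\cdot)}$ is this law at node $j$ minus $\mathbf e_{X(j,\cdot)}$. Summing over a neighborhood and rescaling gives, for $x\in w^{-1}\mathbb Z^N$,
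$$Y^w(x,t)=Y^w(x,0)+\int_0^t\Big[w^{-N}\!\!\sum_{j\in\mathfrak N(wx)}\!\!\big(u^w(j/w,s)-\mathbf c\big)-w^{-N/2}Y^w(x,s)\Big]ds+\mathcal M^w(x,t),$$
where $\mathcal M^w(x,\cdot)$ is a martingale.

Restrict $x$ to a bounded set and $t$ to $[0,T]$. The number $Q$ of clock rings in the neighborhoods involved is Poisson with mean $O(w^{N/2})$. We estimate the three terms in turn.

- Each coordinate of $\mathcal M^w(x,\cdot)$ has quadratic variation at most $w^{-N}Q$. The Burkholder–Davis–Gundy inequality gives $\mathbb E\sup_{t\le T}|\mathcal M^w(x,t)|^8\preceq w^{-2N}$. There are $O(w^N)$ points $x$, so $\mathcal M^w\to0$ uniformly in probability.
- We have $w^{-N/2}|Y^w(x,s)|\le w^{-N/2}|Y^w(x,0)|+w^{-N}Q$. This also tends to $0$ uniformly in probability.
- By (1.1), the normalized sum differs from $K(u^w(\cdot,s)-\mathbf c)(x)$ by $O(1/w)$.

Thus $Y^w-b^w-\mathcal Iu^w\to0$ locally uniformly in probability.

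Apply Skorokhod's representation theorem to $b^w$, jointly with the suprema of this error over the sets $[-n,n]^N\times[0,n]$. Then sample each discrete process conditionally on these variables. In the resulting coupling, $Y^w-B-\mathcal Iu^w\to0$ locally uniformly almost surely.

By Lemma 2.4, every subsequence of $(Y^w)$ has a further subsequence converging to a solution with data $B$. By Theorem 2.1 that solution is unique. ∎

### 3.2 Limiting states

In this section $\mathcal N$ is convex and symmetric, and either $V=\mathcal S$ or $N=1$. On the torus we identify a slab with its image.

Theorem 1.1 reaches only times of order $w^{-N/2}$, whereas it takes time of order $\log w$ for all clocks in a slab to ring. As in [HS20, Section 3.2], we bridge this gap by allowing a dominated region to shrink slightly.

**Lemma 3.1.** *Let $S$ be a slab of thickness greater than $1$, and let $S'$ be a slab in its interior. Fix an opinion $m$ and $T,\eta>0$. Let $H_w$ be the event that $Y^w_m(\cdot,T)-Y^w_{m'}(\cdot,T)\ge\eta$ on $S$ for all $m'\ne m$. Let $F_w(S',m)$ be the event that every node of $wS'$ has opinion $m$ at all large times. Then*
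$$\mathbb P[H_w\setminus F_w(S',m)]\to0\quad\text{as }w\to\infty.$$

*Proof.* We may enlarge $S'$ to have thickness greater than $1$. Put $L=8(N+1)$. Choose slabs
$$S=S_0\supset S_1\supset\dots\supset S_{L+1}=S',$$
each in the interior of the previous one. Let $\sigma^l_j=1$ if $j\in wS_l$ and $\sigma_j^l=-1$ otherwise. Put $\Sigma_l(i)=\sum_{j\in\mathfrak N(i)}\sigma^l_j$. For some $c>0$ and all large $w$,
$$\Sigma_l>0\ \text{ on }wS_l\quad(l\le L+1),\qquad\Sigma_l\ge cw^N\ \text{ on }wS_{l+1}\quad(l\le L). \tag{3.1}$$

To see this, note that Lemma 2.5(a) and convergence of Riemann sums give a lower bound of order $w^N$ on any fixed slab in the interior of $S_l$. If $i/w\in S_l$ is sufficiently close to a face, then the closed half of $\mathfrak N(i)$ pointing into $S_l$ lies in $wS_l$. By symmetry, that half contains a strict majority of $\mathfrak N(i)$.

For $m'\ne m$ put
$$\chi_j(t)=1_{X(j,t)=m}-1_{X(j,t)=m'},\qquad\Xi_{m'}(i,t)=\sum_{j\in\mathfrak N(i)}\chi_j(t).$$
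Starting at time $Tw^{-N/2}$, run consecutive stages $l=0,\dots,L$ of lengths
$$s_0=w^{-1/4},\qquad s_1=\dots=s_L=\tfrac18\log w.$$

Consider stage $l$, which starts at a deterministic time $t$. Let $\xi_j$ be the waiting time after $t$ until clock $j$ rings. The $\xi_j$ are independent standard exponentials, independent of the past.

Up to and including the first time at which some $\Xi_{m'}(i,\cdot)$ with $i\in wS_l$ is nonpositive, every node of $wS_l$ that rings adopts $m$. Up to and including that time we therefore have
$$\Xi_{m'}(i,t+s)\ge\Xi_{m'}(i,t)+\sum_{j\in\mathfrak N(i)}(\sigma_j^l-\chi_j(t))1_{\xi_j\le s}=e^{-s}\,\Xi_{m'}(i,t)+(1-e^{-s})\Sigma_l(i)+\mathcal R(s), \tag{3.2}$$
where
$$\mathcal R(s)=\sum_{j\in\mathfrak N(i)}(\sigma^l_j-\chi_j(t))\big(1_{\xi_j\le s}-1+e^{-s}\big).$$

With probability tending to $1$, simultaneously for all $l$, $m'$ and $i\in wS$,
$$\sup_{s\le s_l}|\mathcal R(s)|\le\min(s_l,1)^{1/2}\,w^{N/2}\log w. \tag{3.3}$$
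Indeed, split the sum according to the value of $\sigma^l_j-\chi_j(t)\in\{0,\pm1,\pm2\}$. Each part is a constant times the difference between a nondecreasing process and its mean, and the mean has derivative $O(w^N)$. So it suffices to bound each part on a time grid of spacing at most $w^{-N}$. Bernstein's inequality bounds each failure probability by $2e^{-c'\log^2w}$, and the number of events is polynomial in $w$.

Assume $H_w$ and (3.3).

At the start of stage $0$ we have $\Xi_{m'}\ge\eta w^{N/2}$ on $wS_0$, and the error in (3.3) is $o(w^{N/2})$. By (3.1) and (3.2), all $\Xi_{m'}$ stay positive on $wS_0$ throughout the stage. At its end they are at least $\frac c2w^{N-1/4}$ on $wS_1$.

Suppose they are at least $\frac c2w^{N-1/4}$ on $wS_l$ at the start of stage $l\ge1$. The first term on the right of (3.2) is then at least $\frac c2w^{N-3/8}$, which exceeds $w^{N/2}\log w$ for large $w$. So positivity on $wS_l$ persists throughout the stage. At its end, the second term gives $\Xi_{m'}\ge\frac c2w^N$ on $wS_{l+1}$, and the induction continues.

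Thus, during a period of length at least $(N+1)\log w$, every node of $wS'$ that rings adopts $m$. There are $O(w^N)$ such nodes, so all of them ring in this period with probability $1-O(1/w)$. Once they all hold opinion $m$ they keep it forever, since $\Sigma_{L+1}>0$ on $wS'$. ∎

**Proposition 3.2.** *In the coupling of Theorem 1.1, on the event that $Y$ settles on a strict stripe pattern $v$, we have $\mathcal A^w\to\mathcal A(v)$ in probability.*

*Proof.* Fix an opinion $m$ and a slab $S'$ with rational parameters. Let $G(S',m)$ be the event that $Y$ settles and that $S'$ lies in the interior of a stripe of opinion $m$.

On this event there are rational $S,T,\eta$ as in Lemma 3.1 such that $Y_m(\cdot,T)-Y_{m'}(\cdot,T)\ge2\eta$ on $S$ for all $m'\ne m$. For these parameters, Theorem 1.1 shows that $H_w$ holds for all large $w$. There are countably many choices of $S,T,\eta$, so Lemma 3.1 gives
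$$\mathbb P[G(S',m)\setminus F_w(S',m)]\to0.$$

Fix a compact set and $\varepsilon>0$. Its points at distance at least $\varepsilon$ from the boundaries of the stripes are covered by finitely many rational slabs $S'$, each interior to a stripe. There are only countably many such finite families. So, on the event that $Y$ settles and outside an event of probability $o(1)$, every node at such a point has the final opinion prescribed by $v$. Since the compact set and $\varepsilon$ are arbitrary, this gives local Hausdorff convergence in probability. ∎

*Proof of Theorem 1.2.* Convergence follows from Propositions 2.8 and 3.2.

Let $v_0$ be any strict pattern on the torus. In each of its stripes choose a slab of thickness greater than $1$ that omits only a thin layer along the boundary. If $v_0$ is constant, choose a slab of thickness greater than $1$ that covers the torus.

By Lemma 2.5(a), on each chosen slab the opinion of $v_0$ leads $K(v_0-\mathbf c)$. By (CM), with positive probability the same opinions lead $B$ on these slabs. By Lemma 2.5(b), the limit $v$ then agrees with $v_0$ on them.

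If $v_0$ is constant, this means $v=v_0$. Otherwise $v$ has the same normal as $v_0$, and exactly one interface in each thin layer. The layers can be made arbitrarily thin, so $v_0$ is in the support.

Finally, for primitive $q$, a function of $q\cdot x$ is $R\mathbb Z^N$-periodic exactly when it has period $R$ in the variable $q\cdot x$. So a nonconstant strict pattern with normal $q$ exists if and only if $R>2h(q)$. ∎

*Proof of Theorem 1.3.* Combine Propositions 2.11 and 3.2. ∎

## 4 Open problems

Three parts of the questions in [HS20, Section 4] about the final configuration are not settled here.

For $M\ge3$ on the circle, we have not removed the exceptional event in Theorem 1.3(b). Our argument starts from an interval on which one opinion leads, and we have not shown that such an interval must appear.

For $M\ge3$ and $N\ge2$ there is no comparison principle, so Lemma 2.9 does not apply. Limits in which three opinions meet may occur.

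On $\mathbb Z^N$ with $N\ge2$, Theorem 1.1 describes the early phase, but the final configuration remains unknown. The proof of Lemma 2.9 uses compactness of the torus, both to keep the two interfaces apart and to find a point of contact.
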